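\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\un}{\underline}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}

\title[Finite depth water waves with weak surface tension]{Global well-posedness and scattering for the three dimensional finite depth water waves with weak surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\subjclass[2020]{35Q35, 76B15, 76B45}
\keywords{Water waves; surface tension; finite depth; scattering; angular regularity}

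\begin{abstract}
We study the irrotational gravity-capillary water wave system with a two dimensional free surface over a flat bottom. Small global solutions are known in infinite depth, and in finite depth when either gravity or surface tension is absent. We prove global well-posedness and scattering for small data with angular regularity, for every Bond number $0<\sigma<1/3$. The main tools are a convolution estimate on thickened hypersurfaces, in which angular regularity takes the place of transversality, and a norm which measures the energy in $L^\infty_t$ and the wave action in $V^2_t$.
\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the Cauchy problem for the gravity-capillary water wave system in $\R\times\R^2$:
\begin{equation}\label{WW}
\begin{cases}
\partial_th=G(h)\psi,\\
\partial_t\psi=-h+\sigma\nabla\cdot\dfrac{\nabla h}{\sqrt{1+|\nabla h|^2}}-\dfrac{|\nabla\psi|^2}2+\dfrac{(G(h)\psi+\nabla h\cdot\nabla\psi)^2}{2(1+|\nabla h|^2)},\\
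(h,\psi)(0)=(h_0,\psi_0).
\end{cases}
\end{equation}
The fluid occupies $\{(x,y)\mid-1<y<h(t,x)\}$, $\psi$ is the trace of the velocity potential on the surface, and $G(h)$ is the Dirichlet--Neumann operator with the Neumann condition at the bottom. Gravity and depth are normalized to one, so that $\sigma>0$ is the Bond number. In terms of
\begin{equation}\label{defu}
u=(1-\sigma\Delta)^{\frac12}h+i(|D|\tanh|D|)^{\frac12}\psi,\qquad \La(r)=r\sqrt{(1+\sigma r^2)\frac{\tanh r}r},
\end{equation}
the linearized system reads $\partial_tu+i\La(|D|)u=0$. We will construct global solutions in the case of weak surface tension, $0<\sigma<1/3$. For water, this covers every depth larger than about five millimeters.

The local theory is well understood, see Wu \cite{Wu99}, Alazard, Burq, and Zuily \cite{ABZ}, and Lannes \cite{Lan}. The global theory depends strongly on the dispersion relation. We begin with infinite depth. Germain, Masmoudi, and Shatah \cite{GMS12} and Wu \cite{Wu11} obtained small global solutions for pure gravity waves, and Ifrim, Pineau, and Tataru \cite{IPT} recently removed the localization of the data. Pure capillary waves were treated in \cite{GMS15}. When both forces act, there are quadratic resonances and free waves decay only like $t^{-5/6}$. Deng, Ionescu, Pausader, and Pusateri \cite{DIPP} overcame these difficulties and proved global regularity.

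In finite depth, Wang established small data global regularity for pure gravity waves \cite{Wang19} and for pure capillary waves \cite{Wang20}. With both forces, Ming, Zhang, and Zhang \cite{MZZ} proved large time existence in the long wave regime, and Buffoni, Groves, and Wahl\'en \cite{BGW} constructed fully localized solitary waves of arbitrarily small amplitude for $0<\sigma<1/3$. The long time behavior of small solutions in this range is left open in the introduction of \cite{Wang20}, and we know of no global result for it.

This range has the difficulties of \cite{DIPP}: the function $\La$ has an inflection point, and $\La(2r)=2\La(r)$ for some $r>0$, which is a space-time resonance. The bottom adds three more. The quadratic terms lose their null structure at low frequencies. There is $r_*>0$ with $\La'(r_*)=\La'(0)$, so that a long wave and two short waves can be resonant and travel with one and the same velocity \cite{DR}. Finally, $\sigma$ cannot be scaled out, and the relative positions of these frequencies vary with it.

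Angular regularity has been used for scattering problems with quadratic nonlinearities in $\R^3$, see e.g. \cite{GLNW,GHN}. In $\R^2$, Hirayama, Kinoshita, and Okamoto \cite{HKO}, building on a geometric observation of Bejenaru \cite{Bej}, found that it can replace the transversality condition in the convolution estimate on thickened radial hypersurfaces, at the price of one logarithm. They applied this to the local well-posedness of a quadratic Schr\"odinger equation at low regularity. We apply their idea to long time intervals.

Let $\Omega=x_1\partial_2-x_2\partial_1$ and
\[
\|(h_0,\psi_0)\|_X=\sum_{j+|k|\le110}\bigl(\|\partial_x^k\Omega^jh_0\|_{L^1}+\|\partial_x^k\nabla\Omega^j\psi_0\|_{L^1}\bigr).
\]
\begin{thm}\label{main}
Let $0<\sigma<1/3$. There exists $\ep_0=\ep_0(\sigma)>0$ with the following property. If $h_0,\psi_0\in L^2(\R^2)$ are real-valued and $\ep:=\|(h_0,\psi_0)\|_X\le\ep_0$, then \eqref{WW} has a unique solution $(h,\psi)\in C(\R;H^{51}\times H^{50+\frac12})$. It satisfies
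\[
\|u\|_{L^\infty(\R;H^{50})}+\|(h,\nabla h,\nabla\psi)\|_{L^2(\R;L^\infty)}\lesssim\ep,
\]
and there exist $u_\pm\in H^{50}$ such that $\|u(t)-e^{-it\La(|D|)}u_\pm\|_{H^{50}}\to0$ as $t\to\pm\infty$.
\end{thm}
\begin{rem}
The theorem applies to small multiples of arbitrary Schwartz data, and no value of $\sigma\in(0,1/3)$ is excluded. The numbers of derivatives are not optimized. The proof uses $\La'''(0)\ne0$ and therefore does not reach $\sigma=1/3$.
\end{rem}

Let us describe the three ingredients of the proof. The first is a version of the convolution estimate of \cite{HKO} for $\La$, with thickness $1/T$ (Theorem~\ref{conv}). It controls the quadratic terms on $[T,2T]$ up to a power of $\log T$, and it is insensitive to the inflection point and to space-time resonances.

The second removes the logarithms. For $t\sim T$, we write $u$ as a free wave, determined by the solution at a time $T^c$ with $c\ll1$, plus a remainder. Every interaction with the free wave gains a power of $T$ (Theorem~\ref{osc}). This is an $L^2$ lemma of the kind introduced in \cite{DIP,DIPP}, but any positive power is enough for us. If the remainder has size $(\log T)^{-A}$, its self-interaction has size $(\log T)^{C-2A}$, and the argument closes for large $A$.

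The third deals with the quasilinear nature of \eqref{WW}. As in \cite{RT,Lan}, we differentiate the system in time, and we use the second variation of the Hamiltonian as the energy. We measure $u$ in $L^\infty_tL^2_x$, but only $\La^{-1/2}u$ in the space $V^2$ of \cite{HHK}, which is related to the short time method (see e.g. \cite{IKT}). Since the quadratic symbol is small near resonances, as in \cite{DIPP}, the same trilinear estimates control both norms.

Section~\ref{S2} contains the function spaces, the Hamiltonian formulation, and the deduction of Theorem~\ref{main} from two trilinear estimates. Section~\ref{S3} establishes the convolution estimates, from which we derive the trilinear estimates in Section~\ref{S4}. The properties of $\La$ used along the way are verified in Section~\ref{S5}.

\section{Notation and Preliminaries}\label{S2}
We fix $\sigma\in(0,1/3)$. Implicit constants may depend on $\sigma$, and so may the constants $C\gg1$ and $0<c\ll1$, which change from line to line. Fix an even $\chi\in C_0^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$. For $\la\in2^{\mathbb Z}$, put $P_\la=\chi(|D|/\la)-\chi(2|D|/\la)$. We write
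\[
\La=\La(|D|),\quad\un r=\min(r,1),\quad\jp{v,w}=\operatorname{Re}\int v\overline w\,dx,\quad v^+=v,\quad v^-=\overline v.
\]
The symbol $\int_*$ stands for integration over $\xi_1+\xi_2+\xi_3=0$. We put $r_j=|\xi_j|$, $\La_j=\La(r_j)$, $\La_j'=\La'(r_j)$, and so on. For $\iota\in\{\pm1\}^3$, let
\[
\Phi=\iota_1\La_1+\iota_2\La_2+\iota_3\La_3,\qquad\cT_\iota[p](v_1,v_2,v_3)=\int_*p(\xi_1,\xi_2,\xi_3)\prod_j\widehat{v_j^{\iota_j}}(\xi_j).
\]

The function $\La$ is an odd real analytic diffeomorphism of $\R$ with $\La'(0)=1$ and $\La'''(0)=3\sigma-1<0$. For $r>0$, we have $\La(r)\sim r\jp r^{1/2}$ and $\La'(r)\sim\jp r^{1/2}$. Moreover,
\begin{equation}\label{asym}
\La(r)=\sqrt\sigma\,r^{\frac32}\bigl(1+O(|r|^{-2})\bigr)\qquad(|r|\to\infty,\ |\arg r|\le\pi/4).
\end{equation}
The next lemma is proved in Section~\ref{S5}.
\begin{lem}\label{infl}
There is $r_0>0$ such that $\La''<0$ on $(0,r_0)$, $\La''>0$ on $(r_0,\infty)$, and $\La'''(r_0)>0$.
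\end{lem}
For $R\ge1$, we cut off the degenerate frequencies by
\[
\zeta_R(r)=\chi(2r/R)\bigl(1-\chi(Rr)\bigr)\bigl(1-\chi(R(r-r_0))\bigr).
\]
Note that $\zeta_1=0$ and $\zeta_{2R}\zeta_R=\zeta_R$.

\subsection{Function Spaces}
From now on, $T\ge1$ is dyadic, $\ell=\log(2+T)$, and $I$ is a compact interval with $|I|\le2T$. Functions $v:I\to L^2(\R^2)$ are assumed right continuous and are extended by zero outside $I$.
\begin{defn}
Let
\[
\operatorname{var}(v)=\sup_{t_0<\dots<t_n\text{ in }I}\Bigl(\sum_k\|e^{it_{k+1}\La}v(t_{k+1})-e^{it_k\La}v(t_k)\|_{L^2}^2\Bigr)^{\frac12},
\]
$\|v\|_V=\sup_I\|v(t)\|_{L^2}+\operatorname{var}(v)$, and $[v]_I=\operatorname{var}(\La^{-1/2}v)$. Define
\begin{align*}
\|v\|_{Y^a}&=\|v\|_{L^\infty_IH^a}+\|\jp D^a\La^{-\frac12}v\|_V,\\
\|z\|_Z&=\sum_{j=0,1}\|\jp D^8\La^{-\frac12}\Omega^jz\|_V+\sup_\la\la^{-1}\jp\la^2\|P_\la(\partial_t+i\La)z\|_{L^1_IL^\infty_x},\\
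\|\phi\|_{W_p}&=\sum_\la\jp\la^4\|P_\la\phi\|_{L^p(\R^2)}.
\end{align*}
\end{defn}
Bernstein's inequality gives $\|\phi\|_{W_\infty}\lesssim\|\phi\|_{H^6}$ and $\|\phi\|_{W_2}\lesssim\|\phi\|_{H^6}+\|\La^{-1/2}\phi\|_{L^2}$. Let $Q_{\le L}=e^{-it\La}\chi(D_t/L)e^{it\La}$, which is bounded on $L^q_tL^2_x$. Put $Q_{1/T}=Q_{\le1/T}$, and $Q_L=Q_{\le L}-Q_{\le L/2}$ for dyadic $L>1/T$.

\begin{lem}\label{lin}
\begin{enumerate}[label=(\roman*),leftmargin=22pt]
\item We have
\[
\|Q_Lv\|_{L^2_{t,x}}+\|(1-Q_{\le L})v\|_{L^2_{t,x}}+L^{-1}\|(\partial_t+i\La)Q_{\le L}v\|_{L^2_{t,x}}\lesssim L^{-\frac12}\|v\|_V.
\]
In the last two terms, $L>0$ is arbitrary.
\item If $(\partial_t+i\La)v=-i\La F$ with $F\in C(I;H^2)$, then $[v]_I^2\le\sup_w|\int_I\jp{F,w}dt|$. Here $w$ runs over functions with $\|\La^{-1/2}w\|_V\lesssim[v]_I$ and $\|w\|_{L^\infty_IH^a}\le2\|v\|_{L^\infty_IH^a}$ for all $a$.
\item $\|P_\la v\|_{L^2_IL^\infty_x}\lesssim\ell^2\jp\la^2(\|P_\la v\|_V+\|\Omega P_\la v\|_V)$.
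\item $\|e^{-it\La}\zeta_R(|D|)\phi\|_{L^\infty}\lesssim R^C|t|^{-1}\|\phi\|_{L^1}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $f=e^{it\La}v$. Splitting $\R$ into translates of $[0,|s|)$, we see that $\|f(\cdot+s)-f\|_{L^2_{t,x}}\lesssim|s|^{1/2}\|v\|_V$. Together with $\|f\|_{L^2_{t,x}}\lesssim T^{1/2}\|v\|_V$, this gives (i). For (ii), let $\phi_k=f(t_{k+1})-f(t_k)$ and $w=i\sum_k\mathbf1_{[t_k,t_{k+1})}e^{-it\La}\phi_k$. Then $\sum_k\|\La^{-1/2}\phi_k\|_{L^2}^2=\int_I\jp{F,w}dt$.

For (iii), we argue as in \cite{KSS}. Suppose that $\widehat\phi$ is supported in a quadrant bisected by the first axis. The change of variables $\xi\mapsto(\La(|\xi|),\xi^{(2)})$ and $\La'\gtrsim1$ give $\|e^{-it\La}\phi\|_{L^\infty_{x_1}L^2_{t,x_2}}\lesssim\|\phi\|_{L^2}$. Hence $\|e^{-it\La}\phi\|_{L^2(\R\times\{|x|\le\rho\})}\lesssim\rho^{1/2}\|\phi\|_{L^2}$ for every $\phi$. Summing over dyadic $\rho\le T$ and using unitarity for $|x|\ge T$, we get
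\[
\|\jp x^{-\frac12}e^{-it\La}\phi\|_{L^2_IL^2_x}\lesssim\ell^{\frac12}\|\phi\|_{L^2}.
\]
By the Sobolev inequality, applied in polar coordinates for $|x|\ge1$,
\[
\|\phi\|_{L^\infty}\lesssim\sum_{j\le1,|k|\le2}\|\jp x^{-\frac12}\partial_x^k\Omega^j\phi\|_{L^2}.
\]
This proves (iii) for free waves, with $\ell^{1/2}$ in place of $\ell^2$. Now $Q_{\le1}v$ is a superposition of modulated free waves, and $\int_{|\nu|\le2}\|\mathcal F_tf(\nu)\|_{L^2}d\nu\lesssim\ell\|v\|_V$ by (i). The part $(1-Q_{\le1})v$ is bounded by (i) and Bernstein's inequality.

The kernel in (iv) is a multiple of $\int e^{-it\La(r)}J_0(|x|r)\zeta_R(r)r\,dr$. If $|x|\ll|t|$, we write $J_0$ as an average of plane waves and integrate by parts in $r$. If $|x|\gtrsim|t|$, the asymptotics of $J_0$ give a factor $|t|^{-1/2}$. Van der Corput's lemma gives another one, since $|\La''|\gtrsim R^{-1}$ on $\operatorname{supp}\zeta_R$ by Lemma~\ref{infl}.
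\end{proof}

\subsection{The Hamiltonian formulation}
It is classical \cite{Zak,CS,Lan} that \eqref{WW} is the system $\partial_th=\delta\mathcal H/\delta\psi$, $\partial_t\psi=-\delta\mathcal H/\delta h$, where
\[
\mathcal H=\frac12\int\bigl(\psi G(h)\psi+h^2\bigr)dx+\sigma\int\bigl(\sqrt{1+|\nabla h|^2}-1\bigr)dx.
\]
With $g(r)=r\tanh r$, the quadratic part of $\mathcal H$ is $\frac12\|u\|_{L^2}^2$ and the cubic part is $\frac12\int h(|\nabla\psi|^2-(g(|D|)\psi)^2)dx$. By \eqref{defu}, the system becomes $\partial_tu=-i\La\nabla\mathcal H(u)$, the gradient being taken with respect to $\jp{\cdot,\cdot}$.

\begin{lem}\label{Ham}
For $u\in H^6$ with $\|u\|_{W_\infty}\ll1$, this equation takes the form
\begin{equation}\label{eq}
(\partial_t+i\La)u=-i\La\cN(u),\qquad\cN(u)=\sum_{n\ge2}B_n(u,\dots,u).
\end{equation}
The forms $\jp{B_n(v_1,\dots,v_n),v_{n+1}}$ are real multilinear, symmetric, and invariant under translations and rotations. If $|a|\le2$, $1\le p\le\infty$, and $1/p=\sum_j1/p_j$, then
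\begin{align}
\|B_n(v_1,\dots,v_n)\|_{H^a}&\le C^n\|v_1\|_{H^a}\prod_{j\ge2}\|v_j\|_{W_\infty},\label{B1}\\
\|P_\la B_n(v_1,\dots,v_n)\|_{L^p}&\le C^n\jp\la^4\prod_j\|v_j\|_{W_{p_j}}.\label{B2}
\end{align}
Moreover, $\jp{B_2(v_1,v_2),v_3}$ is a constant multiple of $\sum_\iota\cT_\iota[b_\iota](v_1,v_2,v_3)$, where
\begin{equation}\label{symb}
b_\iota=\sum_{(j,k,l)\ \mathrm{cyclic}}\iota_k\iota_l\frac{\xi_k\cdot\xi_l+g_kg_l}{\sqrt{(1+\sigma r_j^2)g_kg_l}}.
\end{equation}
\end{lem}
\begin{proof}
Formula \eqref{symb} is read off from the cubic part of $\mathcal H$. For the rest, we flatten the domain as in \cite{NR}, using the map $(x,y)\mapsto(x,y+(1+y)h)$ on $\mathcal S=\R^2\times(-1,0)$. Then $\int\psi G(h)\psi$ is the minimum of $\int_{\mathcal S}(1+\mathsf M)\nabla\varphi\cdot\nabla\varphi$ subject to $\varphi|_{y=0}=\psi$, where
\[
\mathsf M=\begin{pmatrix}hI_2&-(1+y)\nabla h\\-(1+y)\nabla h^T&\dfrac{(1+y)^2|\nabla h|^2-h}{1+h}\end{pmatrix}.
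\]
Let $\Pi$ be the orthogonal projection of $L^2(\mathcal S)^3$ onto the gradients of functions vanishing at $y=0$. Put $e=\nabla_{x,y}\frac{\cosh((1+y)|D|)}{\cosh|D|}\psi$, so that $\Pi e=0$. The minimizer satisfies $\nabla\varphi=e-\Pi\mathsf M\nabla\varphi$. Therefore
\[
\int\psi G(h)\psi\,dx=\|e\|_{L^2(\mathcal S)}^2+\sum_{k\ge0}(-1)^k\int_{\mathcal S}\mathsf M(\Pi\mathsf M)^ke\cdot e.
\]
The part of degree $n\ge3$ is thus a sum of at most $C^n$ chains $\int_{\mathcal S}\mathsf M_1\Pi\mathsf M_2\cdots\Pi\mathsf M_ke\cdot e$. Here each $\mathsf M_j$ is a monomial in $(h,\nabla h)$ times a bounded matrix depending on $y$.

Let $\mathcal X_p=L^\infty_yB^3_{p,\infty}(\R^2)$. The linear map $u\mapsto(h,\nabla h,e)$ is bounded from $W_p$ to $\mathcal X_p$ and from $H^a$ to $L^2_yH^a$. The spaces $\mathcal X_p$ obey H\"older's inequality, and $\mathcal X_\infty\cdot L^2_yH^a\subset L^2_yH^a$ for $|a|\le2$. Since $\Pi$ commutes with $\jp D^a$, it is bounded on $L^2_yH^a$. It is also bounded on $\mathcal X_p$. Indeed, the Green function of $|\xi|^2-\partial_y^2$ for our boundary conditions is
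\[
\frac{\cosh(|\xi|(1+\min(y,y')))\sinh(-|\xi|\max(y,y'))}{|\xi|\cosh|\xi|}.
\]
Hence $\Pi F(y)=(0,0,F_3(y))+\int_{-1}^0K(y,y',D)F(y')dy'$, with $|\partial_\xi^kK|\lesssim\jp\xi^{1-|k|}e^{-|\xi||y-y'|/2}$. On an inhomogeneous dyadic block of frequency $\la\ge1$, the operator $K(y,y',D)$ has norm $\lesssim\la e^{-c\la|y-y'|}$ on $L^p$, and the integral of this in $y'$ is $O(1)$.

It follows that the polarization of a chain is bounded by $C^n\prod_j\|v_j\|_{W_{p_j}}$ if $\sum_j1/p_j=1$. It is also bounded if any two arguments are taken in $H^a$ and $H^{-a}$ and the others in $W_\infty$. To see this, use the symmetry of $\Pi$ to evaluate the two outer parts of the chain in $\mathcal X_\infty$, and evaluate the part between the two arguments in $L^2_yH^a$. The expansion of $\sqrt{1+|\nabla h|^2}$ obeys the same bounds. Symmetrization and duality give \eqref{B1} and \eqref{B2}.
\end{proof}

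\subsection{Key trilinear estimates and proof of Theorem~\ref{main}}
The next two propositions are proved in Section~\ref{S4}. In both, $|a|\le3/2$.
\begin{prop}\label{new}
For $z\in C^1(I;L^2)$, we have
\[
\Bigl|\int_I\jp{B_2(z,v),w}dt\Bigr|\lesssim\ell^7\|z\|_Z\|v\|_{Y^a}\|w\|_{Y^{-a}}.
\]
\end{prop}
\begin{prop}\label{old}
Let $I\subset[T,2T]$ and $\operatorname{supp}\widehat\phi\subset\operatorname{supp}\zeta_R(|\cdot|)$. Then
\[
\Bigl|\int_I\jp{B_2(e^{-it\La}\phi,v),w}dt\Bigr|\lesssim R^CT^{-c}\|\phi\|_{L^1}\|v\|_{Y^a}\|w\|_{Y^{-a}}.
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
By time reversal, it is enough to consider $t\ge0$.

\smallskip\noindent\textit{Step 1. The bootstrap.}
Let $\chi_N=\chi(|D|/N)$. We replace $u(0)$ by $\chi_Nu(0)$ and $B_n$ by $\chi_NB_n(\chi_N\cdot,\dots,\chi_N\cdot)$, without changing the notation. The symmetries, \eqref{B1}, \eqref{B2}, and the two propositions remain valid uniformly in $N$. Now \eqref{eq} is an ordinary differential equation in the space of $u$ with spectrum in $\{|\xi|\le2N\}$ and $\La^{-1/2}\Omega^ju\in L^2$ for $j\le50$.

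For a word $\alpha$ of length $|\alpha|$ in the letters $\partial_t,\partial_1,\partial_2,\Omega$, let $u_\alpha$ and $\cN_\alpha$ be the corresponding derivatives of $u$ and $\cN(u)$. Then $(\partial_t+i\La)u_\alpha=-i\La\cN_\alpha$. Put
\[
\mathcal E(t)=\sum_{|\alpha|\le50}\bigl(\|u_\alpha\|_{L^2}+\|\La^{-\frac12}u_\alpha\|_{L^2}\bigr),\qquad\cW(t)=\sum_{|\alpha|\le32}\|u_\alpha\|_{W_\infty}\lesssim\mathcal E(t).
\]
The invariances of $B_n$ give the Leibniz rule for $\cN_\alpha$. If $|\alpha|\le50$, at most one factor in each term carries more than $25$ letters. Hence, for $\cW\ll1$ and $|a|\le2$,
\begin{equation}\label{tame}
\|\cN_\alpha\|_{H^a}\lesssim\cW\max_{|\gamma|\le|\alpha|}\|u_\gamma\|_{H^a},
\end{equation}
and the terms with $n\ge3$ obey this bound with $\cW^2$ in place of $\cW$.

At $t=0$, words without $\partial_t$ of length at most $100$ satisfy
\[
\|u_\alpha\|_{L^2}+\|\La^{-\frac12}u_\alpha\|_{L^2}+\sup_\la\jp\la^{-1}\|P_\la u_\alpha\|_{L^1}\lesssim\ep.
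\]
By \eqref{eq} and \eqref{B1}, each $\partial_t$ can be exchanged for at most two spatial derivatives. Thus $\mathcal E(0)\lesssim\ep$. Let $\ep_1=C_0\ep$ with $C_0$ large. Put $I_1=[0,2]\cap[0,T_*]$, and $I_T=[T,2T]\cap[0,T_*]$ for $T\ge2$. We assume
\begin{equation}\label{boot}
\sup_{[0,T_*]}\mathcal E\le\ep_1,\qquad[u_\alpha]_{I_T}\le\ep_1\ell^{-16}\quad(|\alpha|\le44,\ T\ge1),
\end{equation}
and prove the same bounds with $\ep_1/2$. By continuity, the solution is then global and \eqref{boot} holds for every $T_*$.

\smallskip\noindent\textit{Step 2. Decomposition of the solution.}
Fix $T$ and $I=I_T$. Let $R=T^\kappa$ and $S=R^{1/4}$, where $\kappa>0$ is small. For $|\alpha|\le44$, define
\[
\phi_\alpha=\zeta_R(|D|)e^{iS\La}u_\alpha(S),\qquad u_\alpha^\flat=e^{-it\La}\phi_\alpha,\qquad u_\alpha^\sharp=u_\alpha-u_\alpha^\flat,
\]
with $\phi_\alpha=0$ if $T=1$. This decomposition commutes with $\nabla$ and $\Omega$.

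By \eqref{B2} and \eqref{eq}, we have $\|P_\la u_\alpha(0)\|_{L^1}+\|P_\la\La\cN_\alpha(t)\|_{L^1}\lesssim\ep_1\jp\la^C$. Duhamel's formula then gives
\[
\|\phi_\alpha\|_{L^1}\lesssim\ep_1R^C,\qquad|\widehat{u_\alpha}(S,\xi)|\lesssim\ep_1S\quad(|\xi|\le r_0+2).
\]
The second bound and \eqref{boot} imply
\[
\|\La^{-\frac12}(1-\zeta_R(|D|))u_\alpha(S)\|_{L^2}\lesssim\ep_1(SR^{-\frac12}+R^{-\frac34})\lesssim\ep_1R^{-\frac14}.
\]
We fix $\kappa$ so small that Lemma~\ref{lin}(iv) and Proposition~\ref{old} yield
\begin{equation}\label{flat}
\|u_\alpha^\flat\|_{L^2_IW_\infty}\lesssim\ep_1T^{-c},\qquad\Bigl|\int_I\jp{B_2(u_\alpha^\flat,v),w}dt\Bigr|\lesssim\ep_1T^{-c}\|v\|_{Y^a}\|w\|_{Y^{-a}}.
\end{equation}
Summing \eqref{boot} over the dyadic intervals between $S$ and $2T$, we obtain the first of the bounds
\begin{equation}\label{sharp}
\|\La^{-\frac12}u_\alpha^\sharp\|_V\lesssim\ep_1\ell^{-15},\qquad\|u_\alpha^\sharp\|_{Y^0}\lesssim\ep_1\ell^{-12}.
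\end{equation}
The second follows from the first and
\begin{equation}\label{interp}
\|\phi\|_{L^2}\lesssim\|\La^{-\frac12}\phi\|_{L^2}^{4/5}\|\phi\|_{H^3}^{1/5}.
\end{equation}
Lemma~\ref{lin}(iii) gives $\|v\|_{L^2_IW_\infty}\lesssim\ell^2\sum_{j\le1}\|\jp D^8\La^{-1/2}\Omega^jv\|_V$. Hence \eqref{flat} and \eqref{sharp} imply
\begin{equation}\label{Wb}
\|\cW\|_{L^2(I)}\lesssim\ep_1\ell^{-13}.
\end{equation}
Let $|\beta|\le25$. Applying \eqref{B2} to $\partial_x^k\cN_\beta$ with $|k|\le7$, we get $\|P_\la\cN_\beta\|_{L^\infty}\lesssim\jp\la^{-3}\cW^2$. Consequently $\|u_\beta^\sharp\|_Z\lesssim\ep_1\ell^{-15}$. Proposition~\ref{new} and \eqref{flat} now give
\begin{equation}\label{tri}
\Bigl|\int_I\jp{B_2(u_\beta,v),w}dt\Bigr|\lesssim\ep_1\ell^{-8}\|v\|_{Y^a}\|w\|_{Y^{-a}}\qquad(|\beta|\le25,\ |a|\le\tfrac32).
\end{equation}

\smallskip\noindent\textit{Step 3. The second bound in \eqref{boot}.}
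Let $|\alpha|\le44$ and write $[u_\alpha]_I=\ep_1q$, so that $q\le1$. By \eqref{interp}, the test functions in Lemma~\ref{lin}(ii) satisfy $\|w\|_{Y^0}\lesssim\ep_1q^{4/5}$. The quadratic terms of $\cN_\alpha$ are
\[
B_2(u_\beta,u_\gamma)=B_2(u_\beta^\flat,u_\gamma)+B_2(u_\gamma^\flat,u_\beta^\sharp)+B_2(u_\beta^\sharp,u_\gamma^\sharp),\qquad|\beta|\le22,\ |\gamma|\le44.
\]
We use \eqref{flat} for the first two terms, and Proposition~\ref{new} and \eqref{sharp} for the third. The terms with $n\ge3$ are bounded by \eqref{Wb}. We get
\[
\ep_1^2q^2\lesssim\ep_1^3\bigl(T^{-c}+\ell^{7-15-12}+\ell^{-26}\bigr)q^{\frac45}.
\]
Thus $q\lesssim\ep_1^{5/6}\ell^{-50/3}$, which is less than $\ell^{-16}/2$ for small $\ep_1$.

\smallskip\noindent\textit{Step 4. The first bound in \eqref{boot}.}
Since $\La u_\alpha=i\partial_tu_\alpha-\La\cN_\alpha$, the estimate \eqref{tame} with $a=3/2$ gives
\begin{equation}\label{ell}
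\|u_\alpha(t)\|_{H^{3/2}}\lesssim\ep_1\qquad(|\alpha|\le49).
\end{equation}
Let $\mathcal Y$ be the sum of $\|u_\alpha\|_{Y^a}$ over the pairs with $a=0$, $|\alpha|\le50$ and with $a=3/2$, $|\alpha|\le49$. It is finite thanks to the regularization. For these pairs, Lemma~\ref{lin}(ii), \eqref{tri}, and \eqref{Wb} give $[\jp D^au_\alpha]_I^2\lesssim\ep_1\ell^{-8}\mathcal Y^2$. Hence $\mathcal Y\lesssim\ep_1+\ep_1^{1/2}\mathcal Y$, and so
\begin{equation}\label{Yb}
\mathcal Y\lesssim\ep_1,\qquad[u_\alpha]_I\lesssim\ep_1^{\frac32}\ell^{-4}\quad(|\alpha|\le50).
\end{equation}

Let $\cB=\cN'(u)=\sum_nnB_n(u,\dots,u,\cdot)$. It is symmetric and has norm $O(\cW)$ on $L^2$. For $|\alpha|\le50$, write $\cN_\alpha=\cB u_\alpha+F_\alpha$. Only words of length at most $49$ occur in $F_\alpha$. Since $i\La$ is antisymmetric,
\[
\frac d{dt}\jp{(1+\cB)u_\alpha,u_\alpha}=\jp{(\partial_t\cB)u_\alpha,u_\alpha}-2\jp{(1+\cB)u_\alpha,i\La F_\alpha}.
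\]
By \eqref{B1} and \eqref{ell}, the terms of degree at least four on the right are $O(\ep_1^2\cW^2)$. The cubic terms are multiples of
\[
\jp{B_2(\partial_tu,u_\alpha),u_\alpha}\quad\text{and}\quad\jp{B_2(u_\beta,u_\gamma),i\La u_\alpha},\qquad|\beta|\le25,\ |\gamma|\le49.
\]
We apply \eqref{tri} with $a=0$ and $a=3/2$, respectively, noting that $\|\La u_\alpha\|_{Y^{-3/2}}\lesssim\|u_\alpha\|_{Y^0}$. The integral of the right-hand side over $I$ is therefore $O(\ep_1^3\ell^{-8})$. Summing this and \eqref{Yb} over $T$, we obtain $\mathcal E(T_*)\lesssim\ep+\ep_1^{3/2}$. The same holds at all earlier times. This closes the bootstrap if $C_0$ is large and then $\ep$ is small.

\smallskip\noindent\textit{Step 5. Conclusion.}
Suppose that $u$ and $\tilde u$ solve the original equation \eqref{eq} up to errors $\mathfrak e$ and $\tilde{\mathfrak e}$, are small in $W_\infty$, and have time derivatives bounded in $W_\infty$. Put $v=u-\tilde u$ and $\widetilde\cB=\int_0^1\cN'(\tilde u+sv)ds$. Then $\partial_tv=-i\La(1+\widetilde\cB)v+\mathfrak e-\tilde{\mathfrak e}$, and hence
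\[
\frac d{dt}\jp{(1+\widetilde\cB)v,v}\lesssim\|v\|_{L^2}^2+\|v\|_{L^2}\|\mathfrak e-\tilde{\mathfrak e}\|_{L^2}.
\]
The regularized solutions have errors $O(N^{-1})$ in $L^2$, so they converge in $L^2$, locally uniformly in time. By \eqref{ell}, the limit is bounded in $H^{50+1/2}$. Thus it is continuous in $H^{50}$ and solves \eqref{eq}. We recover $h$ and $\nabla\psi$ from $u$, and $\psi$ by integrating the second equation of \eqref{WW}. The same inequality gives uniqueness, since a second solution is small near any time at which it agrees with ours.

The $L^2_tL^\infty_x$ bound follows from \eqref{Wb}. By \eqref{boot}, $e^{it\La}u(t)$ converges in $H^{-3/4}$ as $t\to\infty$, and so in $H^{50}$ by interpolation.
\end{proof}

\section{Key convolution estimates}\label{S3}
We parametrize a triangle $\xi_1+\xi_2+\xi_3=0$ by its side lengths $r=(r_1,r_2,r_3)$, an angle of rotation $\theta$, and an orientation. The quantity $d=r_1+r_2+r_3-2\max_jr_j$ vanishes exactly for collinear triangles. The measure in $\int_*$ is $r_1r_2r_3|\xi_1\wedge\xi_2|^{-1}dr\,d\theta$, and Heron's formula gives $4|\xi_1\wedge\xi_2|^2\ge r_1r_2r_3d$. By H\"older's inequality in $\theta$, we obtain for nonnegative functions
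\begin{equation}\label{rad}
\int_*k(r)\prod_jf_j(\xi_j)\lesssim\int_{d>0}k(r)\,d^{-\frac12}\prod_jr_j^{\frac12}\|f_j(r_j\,\cdot)\|_{L^{p_j}(\mathbb S^1)}\,dr,
\end{equation}
where $(p_1,p_2,p_3)=(\infty,2,2)$.

On the right, we may split the domain and relabel so that $r_1\le r_2\le r_3$. Then $d=r_1+r_2-r_3$. In the variables $s_j=\iota_j\La(r_j)$, the level set $\{\Phi=m\}$ is the plane $\Sigma_m=\{s_1+s_2+s_3=m\}$, which we equip with the measure $ds_1ds_2$. By an \emph{$s_j$-section} of $E\subset\Sigma_m$ we mean its intersection with a line $s_j=\mathrm{const}$. If, for some $j$, all $s_j$-sections have measure at most $\eta$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\int_EH_1(s_1)H_2(s_2)H_3(s_3)\lesssim\eta^{\frac12}\prod_j\|H_j\|_{L^2}.
\end{equation}
We thus need to measure the sections of
\[
E(m,\delta)=\{s\in\Sigma_m\mid r_1\le r_2\le r_3,\ r_1\sim\mu,\ r_2\sim\la,\ 0<d\le\delta\}.
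\]
We use the following two lemmas. The first is proved in Section~\ref{S5}.

\begin{lem}\label{col}
There is $c_0>0$ with the following property. If $0<r_1\le r_2\le r_3$ and
\[
|r_1+r_2-r_3|+|\La_1+\La_2-\La_3|\le c_0\un r_1^2\un r_2^2,
\]
then $c_0\le r_2\le c_0^{-1}$ and $\La_3'-\La_j'\ge c_0r_1$ for $j=1,2$.
\end{lem}

\begin{lem}\label{sub}
Let $J$ be a compact interval or square. Let $\mathcal K$ be a compact subset of $C^\infty(J;\R)$ consisting of real analytic functions, none of them identically zero. Then there are $C,c>0$ such that $|\{x\in J\mid|y(x)|\le\eta\}|\le C\eta^c$ for all $y\in\mathcal K$ and $\eta>0$.
\end{lem}
\begin{proof}
For each $(y,x)\in\mathcal K\times J$, some directional derivative of $y$ of finite order is nonzero at $x$. This persists in a neighborhood of $(y,x)$, where van der Corput's sublevel set estimate applies. Finitely many such neighborhoods cover $\mathcal K\times J$.
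\end{proof}

\begin{lem}\label{sec}
\begin{enumerate}[label=(\roman*),leftmargin=22pt]
\item If $\la\gg\jp\mu$, the $s_3$-sections of $E(m,\delta)$ have measure $\lesssim\delta\jp\mu^{1/2}$.
\item Let $\delta+|m|\ll\un\mu^2\un\la^2$. Then $E(m,\delta)$ is empty unless $\la\sim1$. Its $s_1$- and $s_2$-sections have measure $\lesssim\delta/\mu$, and its $s_3$-sections have measure $\lesssim\delta^c$.
\end{enumerate}
\end{lem}
\begin{proof}
The conditions other than $0<d\le\delta$ define a convex subset of $\Sigma_m$, in which we work. In (i), the derivative of $d$ along a line $s_3=\mathrm{const}$ has modulus at least $1/\La_1'-1/\La_2'\gtrsim\jp\mu^{-1/2}$.

In (ii), we may assume $\iota=(1,1,-1)$, since
\begin{equation}\label{signs}
|\Phi|\ge\La_1\quad\text{if }r_1\le r_2\le r_3\text{ and }\iota\ne\pm(1,1,-1).
\end{equation}
Let $\{j,k\}=\{1,2\}$. Along $s_k=\mathrm{const}$, the derivative of $d$ in $s_j$ is $1/\La_j'-1/\La_3'$. By Lemma~\ref{col}, wherever $0\le d\le\delta$ we have $\la\sim1$ and this derivative is $\gtrsim\mu$. So $d$ crosses $[0,\delta]$ at most once, on an interval of length $\lesssim\delta/\mu$.

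Along $s_3=\mathrm{const}$, we have $d=\La^{-1}(s_1)+\La^{-1}(s'-s_1)-r_3$, where $s'=m-s_3\sim1$ and $r_3\sim1$. This function of $s_1\in\R$ is analytic. It is not constant, since its value at $0$ and its limit at $\infty$ differ by $\La^{-1}(s')$. Hence Lemma~\ref{sub} applies.
\end{proof}

Our first estimate is the counterpart of \cite[Theorem 3.4]{HKO}. As there, $\|f\|_{L^2_{\tau,r}L^\infty_\theta}$ is the $L^2(r\,dr\,d\tau)$ norm of the supremum of $|f|$ over circles.

\begin{thm}\label{conv}
Let $M\ge2$, $\la_j,L_j\in[M^{-1},M]$, $\mu=\min_j\la_j$, and $\la=\max_j\la_j$. Suppose that $f_j\ge0$ is supported in $\{|\xi|\sim\la_j,\ |\tau+\iota_j\La(|\xi|)|\le2L_j\}$. Then
\[
(f_1*f_2*f_3)(0)\lesssim(\log M)\jp\mu^2\jp\la\prod_j\Bigl(\frac{L_j}{\La(\la_j)}\Bigr)^{\frac12}\|f_1\|_{L^2_{\tau,r}L^\infty_\theta}\|f_2\|_{L^2}\|f_3\|_{L^2}.
\]
\end{thm}
\begin{rem}
In \cite{HKO}, the three group velocities are not allowed to coincide at a resonance. This condition fails at $r=(0,r_*,r_*)$. The failure costs the factor $\mu^{-1/2}$, which is exactly paid for by the weight $\La^{-1/2}$ in $Y^a$ and $Z$. Our decomposition in $d$ corresponds to the angular decomposition in \cite{HKO}.
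\end{rem}
\begin{proof}
Let $F_j(\nu,r)=r^{1/2}\|f_j(\nu-\iota_j\La(r),r\,\cdot)\|_{L^{p_j}(\mathbb S^1)}$, normalized by $\|F_j\|_{L^2}=1$. We use \eqref{rad} and relabel, so that $r_1\sim\mu$ and $r_2\sim r_3\sim\la$. It remains to bound $\sum_\delta\delta^{-1/2}J_\delta$, summed over dyadic $\delta\lesssim\mu$, where
\[
J_\delta=\int_{r_1\le r_2\le r_3,\ 0<d\le\delta}\ \int_{\nu_1+\nu_2+\nu_3=\Phi}\prod_jF_j(\nu_j,r_j)\,d\nu_1d\nu_2\,dr.
\]
Young's inequality gives $J_\delta\lesssim\delta(\mu L_{\min})^{1/2}$, which disposes of $\delta\le M^{-C}$. So it is enough to prove
\begin{equation}\label{Jd}
J_\delta\lesssim K(\delta L_1L_2L_3)^{\frac12},\qquad K=\jp\mu^{\frac74}\mu^{-\frac12}\la^{-1}\jp\la^{\frac12}.
\end{equation}
For fixed $\nu_j$, put $H_j(s_j)=F_j(\nu_j,r_j)/\La'(r_j)$. Then
\[
J_\delta=\int_{\R^3}\int_{E(\nu_1+\nu_2+\nu_3,\delta)}H_1H_2H_3\,d\nu,\qquad\int\|H_j\|_{L^2}d\nu_j\lesssim\jp{\la_j}^{-\frac14}L_j^{\frac12}.
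\]
If $\la\gg\jp\mu$, then \eqref{CS} and Lemma~\ref{sec}(i) give \eqref{Jd} with $\la^{-1/2}\lesssim K$ in place of $K$. Now assume $\la\lesssim\jp\mu$ and put $L_0=\un\mu^2\un\la^2$. In this range, $K\sim(\La(\mu)/L_0)^{1/2}\gtrsim1$.

If $\delta\gtrsim L_0$, we apply \eqref{CS} with $\eta\sim\La(\mu)\lesssim K^2\delta$, the length of the support of $H_1$. If $\delta+L_{\max}\ll L_0$, Lemma~\ref{sec}(ii) allows us to take $\eta\sim\delta/\mu\sim K^2\delta$.

Finally, suppose that $L_l=L_{\max}\gtrsim L_0$, and fix the other two modulations $\nu_j,\nu_k$. For given $r_j$ and $r_k$, the variable $r_l$ lies in an interval of length $\delta$. Hence the integral of $F_l$ in $r_l$ is at most $\delta^{1/2}\widetilde F(s_j+s_k)$, where
\[
\widetilde F(s)^2=\int F_l(s+\iota_l\La(r)-\nu_j-\nu_k,r)^2dr,\qquad\|\widetilde F\|_{L^2}=1.
\]
Among $H_j,H_k,\widetilde F$, the function with index $1$ is supported in an interval of length $\lesssim\La(\mu)+L_l\lesssim K^2L_l$. Applying \eqref{CS} to these three functions and integrating in $\nu_j,\nu_k$, we get \eqref{Jd}.
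\end{proof}

The second estimate gains a power of $T$ when one wave has a smooth profile. For $\{j,k,l\}=\{1,2,3\}$, put $\omega_j=\iota_j\La_j'/r_j$ and
\begin{equation}\label{Ups}
\Upsilon_j=\omega_j(\omega_k\,\xi_j\cdot\xi_k-\omega_jr_j^2)(\omega_l\,\xi_j\cdot\xi_l-\omega_jr_j^2)-\iota_j\La_j''\omega_k\omega_l(\xi_1\wedge\xi_2)^2.
\end{equation}
Through $2\xi_j\cdot\xi_k=r_l^2-r_j^2-r_k^2$ and $(\xi_1\wedge\xi_2)^2=r_1^2r_2^2-(\xi_1\cdot\xi_2)^2$, we regard $\Upsilon_j$ as a function on $(0,\infty)^3$. It is a multiple of the nondegeneracy function of \cite{DIP,DIPP}. We only need the following information on it, which is proved in Section~\ref{S5}.

\begin{lem}\label{curv}
Let $\iota=(1,1,-1)$ and $r_3=\La^{-1}(\La_1+\La_2)$. For $j=1,2,3$, $M\ge2$, and $\eta>0$,
\[
|\{(r_1,r_2)\mid M^{-1}\le r_1\le r_2\le M,\ |\Upsilon_j|\le\eta\}|\lesssim M^C\eta^c.
\]
\end{lem}

\begin{thm}\label{osc}
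Let $M\ge2$. Let $A$ and $\vartheta$ be smooth functions supported in $[M^{-1},M]$ and $[1,2]$, respectively, with $|A^{(n)}|+|\vartheta^{(n)}|\lesssim_nM^n$. If $f_2,f_3$ are supported in $\{M^{-1}\le|\xi|\le M\}$, then
\[
\Bigl|\int_\R\int_*\vartheta(t/T)e^{-it\Phi}A(r_1)f_2(\xi_2)f_3(\xi_3)\,dt\Bigr|\lesssim M^CT^{-c}\|f_2\|_{L^2}\|f_3\|_{L^2}.
\]
\end{thm}
\begin{proof}
Normalize $f_2$ and $f_3$ in $L^2$. The left-hand side is $O(TM^2)$, so we may assume that $T$ exceeds a large power of $M$. Let $\eta=T^{-c'}$ with $c'$ small. As a function of $(\xi_2,\xi_3)$, the phase satisfies $\nabla_{\xi_j}\Phi=\omega_j\xi_j-\omega_1\xi_1$. Its mixed Hessian has the eigenvalues $\iota_1\La_1''$ on $\xi_1$ and $\omega_1$ on $\xi_1^\perp$. Hence
\[
\mathcal D:=\det\begin{pmatrix}\Phi&\nabla_{\xi_3}\Phi^T\\\nabla_{\xi_2}\Phi&\nabla_{\xi_2}\nabla_{\xi_3}\Phi\end{pmatrix}=\iota_1\La_1''\omega_1\Phi-r_1^{-2}\Upsilon_1.
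\]
We insert smooth cutoffs equal to one on the supports of $f_2,f_3$, and split the integral by $\chi(\mathcal D/\eta)$.

Consider first $|\mathcal D|\ge\eta$. Take $\chi_0\in C_0^\infty((1,2))$ with integral one, and write
\[
\int\vartheta(t/T)e^{-it\Phi}dt=T\iint e^{-iT\rho\rho'\Phi}\vartheta(\rho\rho')\rho\chi_0(\rho)\,d\rho\,d\rho'.
\]
The mixed Hessian of $\Psi=\rho\rho'\Phi$ in $X=(\rho,\xi_2)$ and $X'=(\rho',\xi_3)$ has determinant $(\rho\rho')^2\mathcal D$. We localize to $(M/\eta)^C$ pairs of cubes of side $(M/\eta)^{-C}$, on each of which
\[
|\nabla_X\Psi(X,X')-\nabla_X\Psi(X,X'')|\ge(M/\eta)^{-C}|X'-X''|.
\]
H\"ormander's $TT^*$ argument \cite[Chapter IX]{Stein}, with four integrations by parts, bounds the oscillatory integral operator on $L^2(\R^3)$ by $(M/\eta)^CT^{-3/2}$. This part is thus $O((M/\eta)^CT^{-1/2})$, which is acceptable for small $c'$.

For $|\mathcal D|\le2\eta$, we integrate in $t$ and take absolute values, which produces the factor $T(1+T|\Phi|/M)^{-4}$. The region $|\Phi|\ge T^{-1/2}$ contributes $O(M^CT^{-1})$. On the rest, we use \eqref{rad} and relabel so that $r_1\le r_2\le r_3$. Let $j$ be the new index of $A$. By \eqref{signs}, we may assume $\iota=(1,1,-1)$. It suffices to prove, for $|m|\le T^{-1/2}$ and $\|H_k\|_{L^2}=\|H_l\|_{L^2}=1$, that
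\begin{equation}\label{goal}
\int_Ed^{-\frac12}H_k(s_k)H_l(s_l)\lesssim M^CT^{-c}.
\end{equation}
Here $E\subset\Sigma_m$ is defined by $M^{-1}\le r_1\le r_2\le r_3\le M$, $d>0$, and $|\Upsilon_j|\le M^C\eta$.

Replacing $r_3$ by $\La^{-1}(\La_1+\La_2)$ changes $\Upsilon_j$ by $O(M^C|m|)$. Hence Lemma~\ref{curv} gives $|E|\lesssim M^C\delta_0^2$, where $\delta_0$ is a fixed negative power of $T$. By the Cauchy--Schwarz inequality, the part $d\ge\delta_0$ of \eqref{goal} is at most $\delta_0^{-1/2}|E|^{1/2}\lesssim M^C\delta_0^{1/2}$.

For $d\sim\delta\le\delta_0$, we decompose $r_1,r_2$ dyadically and apply Lemma~\ref{sec}(ii), which is allowed since $\delta_0+|m|\ll M^{-4}$. At least one of $k,l$ differs from $3$. Schur's test therefore bounds this part by $M^C\delta^{-1/2}(\delta\cdot\delta^c)^{1/2}$. Summation over dyadic $\delta\le\delta_0$ gives \eqref{goal}.
\end{proof}

\section{Proof of the trilinear estimates}\label{S4}
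We first examine the symbol \eqref{symb} in the region $r_1\sim\mu$, $r_2\sim\la\gg\jp\mu$. We write $p\in S(K)$ if $|\partial_{\xi_1}^j\partial_{\xi_2}^kp|\lesssim_{j,k}K\mu^{-|j|}\la^{-|k|}$ there, with $\xi_3=-\xi_1-\xi_2$. After localization, such a symbol has a kernel of $L^1$ norm $O(K)$. So, for functions with these frequencies,
\begin{equation}\label{CM}
|\cT_\iota[p](v_1,v_2,v_3)|\lesssim K\|v_1\|_{L^\infty}\|v_2\|_{L^2}\|v_3\|_{L^2}.
\end{equation}
\begin{lem}\label{null}
In this region, $b_\iota\in S(\jp\mu^{1/2}\la^{-1/2})$ and
\[
b_\iota=b'+\Phi b'',\qquad b'\in S(\jp\mu\la^{-1}),\quad b''\in S(\jp\mu^{\frac12}\mu^{-1}\la^{-1}).
\]
\end{lem}
\begin{proof}
We have $\xi_2\cdot\xi_3+r_2r_3=\frac12(r_1^2-(r_2-r_3)^2)\in S(\mu^2)$ and $g_2g_3-r_2r_3\in S(1)$. Hence the term $j=1$ of \eqref{symb} lies in $S(\jp\mu\la^{-1})$. In the other two terms we replace $\xi_3$ by $-\xi_2$, with an error in $S(\mu\jp\mu^{1/2}\la^{-3/2})$. Thus, modulo $S(\jp\mu\la^{-1})$,
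\[
b_\iota=\iota_1\frac{(\iota_2-\iota_3)\,\xi_1\cdot\xi_2+(\iota_2+\iota_3)g_1g_2}{\La_2\sqrt{g_1}}.
\]
Since $\sqrt{g_1}\sim\mu\jp\mu^{-1/2}$, the first claim follows. If $\iota_2=\iota_3$, then $|\Phi|\sim\la^{3/2}$, and we take $b'=0$. If $\iota_2=-\iota_3$, Taylor's formula gives $\Phi+\iota_2\La_2'r_2^{-1}\xi_1\cdot\xi_2\in S(\mu\jp\mu^{1/2})$, and we take $b''=-2\iota_1r_2/(\La_2\La_2'\sqrt{g_1})$.
\end{proof}

In the rest of this section, $\|v\|_{Y^a}=\|w\|_{Y^{-a}}=1$. For dyadic $\la_1,\la_2,\la_3$ with maximum $\la$, put
\[
v_1=P_{\la_1}z,\qquad v_2=\jp{\la_2}^aP_{\la_2}v,\qquad v_3=\jp{\la_3}^{-a}P_{\la_3}w.
\]
Then $\|v_2\|_{Y^0}+\|v_3\|_{Y^0}\lesssim1$. The corresponding piece of $\jp{B_2(z,v),w}$ equals $\jp{B_2(v_1,v_2),v_3}$ times $(\jp{\la_3}/\jp{\la_2})^a$, and this factor is $O(\jp{\la_1}^{3/2})$ unless the piece vanishes. We use Lemma~\ref{null} if $\la\gg\jp{\la_1}$ and \eqref{B1} otherwise. Since $\|v_j\|_{L^\infty_IL^2}\lesssim\un\la_j^{1/2}$ for $j=2,3$, we get the crude bound
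\begin{equation}\label{crude}
|\jp{B_2(P_{\la_1}z,P_{\la_2}v),P_{\la_3}w}|\lesssim\jp{\la_1}^6\|P_{\la_1}z(t)\|_{L^\infty}\prod_{j=2,3}\min(\la_j,\la_j^{-1})^{\frac14}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{new}]
Let $\|z\|_Z=1$. By Bernstein's inequality, the integral of \eqref{crude} over $I$ is $\lesssim T\prod_{j=1}^3\min(\la_j,\la_j^{-1})^{1/4}$. So we may restrict to the $O(\ell^3)$ triples with $T^{-4}\le\la_j\le T^4$. For each of them and each $\iota$, it is enough to show
\begin{equation}\label{piece}
\jp{\la_1}^{\frac32}\Bigl|\int_I\cT_\iota[b_\iota](v_1,v_2,v_3)dt\Bigr|\lesssim\ell^4.
\end{equation}
If $\la\gg\jp{\la_1}$, we decompose $b_\iota$ by Lemma~\ref{null}. Otherwise we put $b'=b_\iota=O(\jp\la)$ and $b''=0$. In both cases, $|b'|\lesssim\jp{\la_1}^2\jp\la^{-1}$.

We begin with $b'$. Decompose each $v_j$, extended by zero, into the pieces $Q_Lv_j$ with $1/T\le L\le(2T)^C$ and a remainder. For large $C$, the terms containing a remainder are $O(1)$ by Young's inequality and Lemma~\ref{lin}(i). To each of the other $O(\ell^3)$ terms we apply Plancherel's theorem and Theorem~\ref{conv}. The norm $L^\infty_\theta$ is controlled by the Sobolev inequality on $\mathbb S^1$, since $\Omega$ commutes with the Fourier transform and with $Q_L$. By Lemma~\ref{lin}(i), the contribution to \eqref{piece} is
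\[
\lesssim\ell^4\jp{\la_1}^{\frac32+2+2}\sum_{j=0,1}\|\La^{-\frac12}\Omega^jv_1\|_V\,\|\La^{-\frac12}v_2\|_V\|\La^{-\frac12}v_3\|_V\lesssim\ell^4.
\]

Next we treat $\Phi b''$, which belongs to $S(\jp\mu^{1/2}\la^{-1/2})$ with $\mu=\la_1$. Let $L=\mu\la^{1/2}$ and $\tilde v_j=Q_{\le L}v_j$ for $j=2,3$. We have $\|v_j\|_V\lesssim\la^{3/4}$, while $v_j$ and $\tilde v_j$ are bounded in $L^\infty_tL^2_x$. By \eqref{CM} and Lemma~\ref{lin}(i), (iii), replacing $v_j$ by $\tilde v_j$ in \eqref{piece} costs
\[
\jp\mu^2\la^{-\frac12}\|v_1\|_{L^2_IL^\infty_x}L^{-\frac12}\la^{\frac34}=\jp\mu^2\mu^{-\frac12}\|v_1\|_{L^2_IL^\infty_x}\lesssim\ell^2.
\]
The time derivative of $\cT_\iota[b''](v_1,\tilde v_2,\tilde v_3)$ is $-i\cT_\iota[\Phi b''](v_1,\tilde v_2,\tilde v_3)$ plus three terms in which $\partial_t+i\La$ falls on one argument. Integrating over $I$, we bound the remaining contribution by
\[
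\frac{\jp\mu^2}{\mu\la}\Bigl(\|v_1\|_{L^\infty_IL^\infty_x}+\|(\partial_t+i\La)v_1\|_{L^1_IL^\infty_x}+\|v_1\|_{L^2_IL^\infty_x}L^{\frac12}\la^{\frac34}\Bigr).
\]
The first two terms are $O(1)$ by Bernstein's inequality and the definition of $Z$. The last one is again $\jp\mu^2\mu^{-1/2}\|v_1\|_{L^2_IL^\infty_x}\lesssim\ell^2$. This proves \eqref{piece}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{old}]
Let $\|\phi\|_{L^1}=1$ and $z=e^{-it\La}\phi$. Lemma~\ref{lin}(iv) gives
\begin{equation}\label{dec}
\sum_{\la_1}\jp{\la_1}^6\|P_{\la_1}z(t)\|_{L^\infty}\lesssim R^CT^{-1}\qquad(t\in I).
\end{equation}
Let $M=T^{c'}$ with $c'$ small. By \eqref{crude}, the integral is $O(R^C)$, which suffices if $M\le2R$. Assume $M>2R$.

By \eqref{crude} again, we may restrict $\la_2,\la_3$ to $[M^{-1},M]$ with an error $O(R^CM^{-1/4})$. After this, $\|v\|_V+\|w\|_V\lesssim M^3$. We start a new subinterval each time $e^{it\La}v$ or $e^{it\La}w$ has moved by $M^{-4}$ in $L^2$. This divides $I$ into $O(M^{14})$ subintervals, on each of which we replace $v,w$ by free waves. We then replace the characteristic function of each subinterval by a cutoff $\vartheta(t/T)$ which is smooth at scale $M^{-21}T$. By \eqref{B1} and \eqref{dec}, the two replacements cThe symbol $b_\iota$ is a finite sum of products of functions of $r_1$, $r_2$, and $r_3$. Moreover,
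\[
\widehat\phi(\xi_1)=\zeta_{2R}(r_1)\int\phi(x)e^{ix\cdot\xi_2}e^{ix\cdot\xi_3}dx,
\]
and similarly for $\overline\phi$. Absorbing all functions of $\xi_2$ and $\xi_3$ into $f_2$ and $f_3$, we can apply Theorem~\ref{osc} on each subinterval, with a power of $M$ in place of $M$. The total is $O(R^CM^{-1/4}+M^CT^{-c})$, with constants independent of $c'$. It remains to choose $c'$ small.
\end{proof}

\section{On the dispersion relation}\label{S5}
We finish with the proofs of Lemmas~\ref{infl}, \ref{col}, and \ref{curv}.

\begin{proof}[Proof of Lemma~\ref{infl}]
Put $x=2r$, $s=\sigma/4$, and $w=sx^2$. Differentiating
\[
\frac{r\La'}\La=\frac12\Bigl(1+\frac x{\sinh x}\Bigr)+\frac w{1+w},
\]
we find that $P(x):=4(1+w)^2(\sinh x)^2\,r^2\La''/\La$ is given by
\[
P(x)=(3w^2+6w-1)\sinh^2x+(6w^2+8w+2)x\sinh x-(1+w)^2x^2(2\cosh x-1).
\]
For even $n\ge4$, define the positive numbers
\begin{gather*}
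p_0(n)=2^{n-1}+2n(n-2),\qquad p_1(n)=3\cdot2^n-4n(n-3),\\
p_2(n)=3\cdot2^{n-1}-2n(n-4).
\end{gather*}
Put also $p_1(2)=24$, $p_2(2)=16$, and $p_2(0)=0$. Then the Taylor series of $P$ is
\[
P(x)=\sum_{n\ge4\text{ even}}p_0(n)\bigl(sq_1(n)+s^2q_2(n)-1\bigr)\frac{x^n}{n!},\qquad q_j(n)=\frac{n!\,p_j(n-2j)}{(n-2j)!\,p_0(n)}.
\]
The values of $q_1$ at $n=4,6,8$ are $12,12,30$, and those of $q_2$ at $n=4,6,8,10$ are $0,72,180,540$. In addition, $p_0(n+2)\le4p_0(n)$ for $n\ge4$, and $p_j(n+2)\ge4p_j(n)$ for $n\ge6$ and $j=1,2$. Hence $q_1$ and $q_2$ are nondecreasing and tend to infinity.

Since $12s-1=3\sigma-1<0$, there is an odd $n_0\ge5$ such that the coefficient of $x^n$ is negative for $n=4$, nonpositive for $n<n_0$, and positive for even $n>n_0$. Thus $x^{-n_0}P(x)$ has a positive derivative on $(0,\infty)$ and runs from $-\infty$ to $\infty$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{col}]
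Take a sequence of triples along which $d=r_1+r_2-r_3$ and $m=\La_1+\La_2-\La_3$ are $o(\un r_1^2\un r_2^2)$. We may assume that $r_1$ and $r_2$ converge in $[0,\infty]$. It is enough to show that $0<\lim r_2<\infty$ and that $(\La_3'-\La_j')/r_1$ has a positive limit for $j=1,2$.

The hypothesis gives
\[
\int_0^{r_1}\bigl(\La'(r_2+r)-\La'(r)\bigr)dr=\La(r_1+r_2)-\La_1-\La_2=o\bigl(r_1\un r_2^2\jp{r_2}^{\frac12}\bigr).
\]
If $r_2\to0$, the left-hand side is comparable to $-r_1r_2^2$, because $\La'''(0)<0$. If $r_2\to\infty$, it is comparable to $r_1r_2^{1/2}$ by \eqref{asym}. Both cases are thus excluded.

Suppose that $\lim r_1>0$, and pass to the limit, where $d=m=0$. Assume $\La_3'\le\La_j'$ for $j=1$ or $j=2$. By Lemma~\ref{infl}, we then have $r_j<r_0$, $\La'\le\La_j'$ on $[r_j,r_3]$, and $\La'>\La_j'$ on $(0,r_j)$. Hence $\La_3-\La_2\le r_1\La_j'<\La_1$, contrary to $m=0$.

Suppose that $r_1\to0$. The mean of $\La'$ over $[r_2,r_3]$ is $(\La_1-m)/(r_1-d)=1+o(r_1)$, and also $\La_1'=1+o(r_1)$. Thus $r_*=\lim r_2$ satisfies $\La'(r_*)=\La'(0)$, which forces $r_*>r_0$ and $\La''(r_*)>0$. It follows that
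\[
\frac{\La_3'-\La_2'}{r_1}\to\La''(r_*),\qquad\frac{\La_3'-\La_1'}{r_1}\to\frac12\La''(r_*).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{curv}]
We first compute $y_j=\Upsilon_j/((\La_2')^2\La_1)$ when $\epsilon=(\jp{r_1}/r_2)^{1/2}$ is small. Write $F\approx G$ for $F=(1+O(\epsilon))G$. By \eqref{asym},
\[
r_3-r_2\approx\La_1/\La_2',\qquad\omega_3\approx-\omega_2,\qquad r_2\La_2''\approx r_2\La_3''\approx\La_2'/2,\qquad\omega_2r_1^2=O(\epsilon\La_1).
\]
Consequently,
\[
\omega_2\,\xi_1\cdot\xi_2\approx\omega_3\,\xi_1\cdot\xi_3\approx\La_1,\qquad(\xi_1\wedge\xi_2)^2\approx r_1^2r_2^2.
\]
Let $\{j,k\}=\{2,3\}$. Since $\xi_2\cdot\xi_3=-r_2r_3+O(r_1^2)$, we also have
\begin{gather*}
\omega_1\,\xi_1\cdot\xi_j-\omega_jr_j^2\approx-\omega_jr_j^2,\\
\omega_k\,\xi_2\cdot\xi_3-\omega_jr_j^2=r_j(\La_3'-\La_2')+O(\epsilon\La_1)\approx\La_1/2.
\end{gather*}
Substituting these into \eqref{Ups}, we obtain
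\begin{equation}\label{yj}
y_1=\frac{r_1^2\La_1''}{\La_1}+O(\epsilon),\qquad y_j=\frac12\Bigl(\frac{r_1\La_1'}{\La_1}-1\Bigr)+O(\epsilon)\quad(j=2,3).
\end{equation}
The main terms are analytic in $r_1\in\R$, and tend to $3/4$ and $1/4$ as $r_1\to\infty$. Hence we can fix $K\gg1$ so that
\begin{equation}\label{low}
y_j\ge1/8\qquad\text{if }K\le r_1\le r_2/K.
\end{equation}

The computation above is also valid for $r_1\ne0$ in a fixed complex neighborhood of $[0,K]$, where $y_j$ is holomorphic in $r_1$ for large $r_2$. In particular, the singularity at $r_1=0$ is removable. Therefore, as $r_2\to\infty$, $y_j(\cdot,r_2)$ converges in $C^\infty([0,K])$ to the main term in \eqref{yj}.

Similarly, by \eqref{asym} and homogeneity, $x\mapsto y_j(xr_2,r_2)$ converges in $C^\infty([K^{-1},1])$ to the corresponding function for the dispersion relation $r^{3/2}$. This limit is analytic, and it is nonzero at $x=K^{-1}$ by \eqref{low}.

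We apply Lemma~\ref{sub} to these two families. Together with \eqref{low}, it shows that there is $K_1$ such that
\[
|\{r_1\in(0,r_2]\mid|y_j|\le\eta\}|\lesssim r_2\eta^c\qquad(r_2\ge K_1).
\]
Since $|y_j|\lesssim M|\Upsilon_j|$ for $r_1\ge M^{-1}$, the claim follows in the region $r_2\ge K_1$. Finally, $(r_1r_2r_3)^3\Upsilon_j$ is a real analytic function of $(r_1,r_2)\in\R^2$, and it is not identically zero by \eqref{low}. Lemma~\ref{sub} on the square $[0,K_1]^2$ gives the claim for $r_2\le K_1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABZ} T. Alazard, N. Burq, and C. Zuily, \emph{On the water-wave equations with surface tension}, Duke Math. J. 158 (2011).
\bibitem{Bej} I. Bejenaru, \emph{Quadratic nonlinear derivative Schr\"odinger equations. Part I}, Int. Math. Res. Pap. (2006).
\bibitem{BGW} B. Buffoni, M. D. Groves, and E. Wahl\'en, \emph{A variational reduction and the existence of a fully localised solitary wave for the three-dimensional water-wave problem with weak surface tension}, Arch. Ration. Mech. Anal. 228 (2018).
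\bibitem{CS} W. Craig and C. Sulem, \emph{Numerical simulation of gravity waves}, J. Comput. Phys. 108 (1993).
\bibitem{DIP} Y. Deng, A. D. Ionescu, and B. Pausader, \emph{The Euler--Maxwell system for electrons: global solutions in 2D}, Arch. Ration. Mech. Anal. 225 (2017).
\bibitem{DIPP} Y. Deng, A. D. Ionescu, B. Pausader, and F. Pusateri, \emph{Global solutions of the gravity-capillary water-wave system in three dimensions}, Acta Math. 219 (2017).
\bibitem{DR} V. D. Djordjevic and L. G. Redekopp, \emph{On two-dimensional packets of capillary-gravity waves}, J. Fluid Mech. 79 (1977).
\bibitem{GMS12} P. Germain, N. Masmoudi, and J. Shatah, \emph{Global solutions for the gravity water waves equation in dimension 3}, Ann. of Math. 175 (2012).
\bibitem{GMS15} P. Germain, N. Masmoudi, and J. Shatah, \emph{Global existence for capillary water waves}, Comm. Pure Appl. Math. 68 (2015).
\bibitem{GHN} Z. Guo, Z. Hani, and K. Nakanishi, \emph{Scattering for the 3D Gross--Pitaevskii equation}, Comm. Math. Phys. 359 (2018).
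\bibitem{GLNW} Z. Guo, S. Lee, K. Nakanishi, and C. Wang, \emph{Generalized Strichartz estimates and scattering for 3D Zakharov system}, Comm. Math. Phys. 331 (2014).
\bibitem{HHK} M. Hadac, S. Herr, and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).
\bibitem{HKO} H. Hirayama, S. Kinoshita, and M. Okamoto, \emph{Sharp well-posedness for the Cauchy problem of the two dimensional quadratic nonlinear Schr\"odinger equation with angular regularity}, arXiv:2209.12176.
\bibitem{IPT} M. Ifrim, B. Pineau, and D. Tataru, \emph{Rough global solutions for 3D gravity waves with nonlocalized data}, arXiv:2611.36584.
\bibitem{IKT} A. D. Ionescu, C. E. Kenig, and D. Tataru, \emph{Global well-posedness of the KP-I initial-value problem in the energy space}, Invent. Math. 173 (2008).
\bibitem{KSS} M. Keel, H. F. Smith, and C. D. Sogge, \emph{Almost global existence for some semilinear wave equations}, J. Anal. Math. 87 (2002).
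\bibitem{Lan} D. Lannes, \emph{The Water Waves Problem}, Amer. Math. Soc., 2013.
\bibitem{MZZ} M. Ming, P. Zhang, and Z. Zhang, \emph{Large time well-posedness of the three-dimensional capillary-gravity waves in the long wave regime}, Arch. Ration. Mech. Anal. 204 (2012).
\bibitem{NR} D. P. Nicholls and F. Reitich, \emph{A new approach to analyticity of Dirichlet--Neumann operators}, Proc. Roy. Soc. Edinburgh Sect. A 131 (2001).
\bibitem{RT} F. Rousset and N. Tzvetkov, \emph{Transverse instability of the line solitary water-waves}, Invent. Math. 184 (2011).
\bibitem{Stein} E. M. Stein, \emph{Harmonic Analysis}, Princeton Univ. Press, 1993.
\bibitem{Wang19} X. Wang, \emph{Global solution for the 3D gravity water waves system above a flat bottom}, Adv. Math. 346 (2019).
\bibitem{Wang20} X. Wang, \emph{Global regularity for the 3D finite depth capillary water waves}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020); arXiv:1611.05472.
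\bibitem{Wu99} S. Wu, \emph{Well-posedness in Sobolev spaces of the full water wave problem in 3-D}, J. Amer. Math. Soc. 12 (1999).
\bibitem{Wu11} S. Wu, \emph{Global wellposedness of the 3-D full water wave problem}, Invent. Math. 184 (2011).
\bibitem{Zak} V. E. Zakharov, \emph{Stability of periodic waves of finite amplitude on the surface of a deep fluid}, J. Appl. Mech. Tech. Phys. 9 (1968).
\end{thebibliography}
\end{document}
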